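\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}

\title{Exponential Ergodicity of Semilinear Rough Stochastic Evolution Equations under H\"ormander's Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

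\begin{document}
\maketitle

\begin{abstract}
This paper studies the long-time behaviour of the parabolic equation
$du_t=[Lu_t+f(u_t)]dt+g(u_t)dB^H_t+h(u_t)\circ dW_t$,
where $W$ is a finite-dimensional Brownian motion, $B^H$ is an independent finite-dimensional fractional Brownian motion with $H\in(1/3,1/2]$, and $g,h$ may be nonlinear. Under a H\"ormander condition, an accessibility condition and two a priori bounds, we prove that there is a unique stationary solution and that the laws of solutions converge to it exponentially fast. The main tool is a coupling which modifies only a small independent part of the noise. It needs neither the Markov property nor quantitative bounds on the Malliavin matrix. All hypotheses are verified for two classes of reaction-diffusion systems with multiplicative noise, and for the two-dimensional Navier--Stokes equations forced by four fractional Brownian motions.
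\end{abstract}

\noindent\textit{MSC2020 subject classifications}: 60H15, 60L50, 37A25, 60G22.

\section{Introduction}
The rough path theory of Lyons \cite{Lyo98} and Gubinelli \cite{Gub04} gives a pathwise meaning to equations driven by fractional Brownian motion. Its mild version for parabolic equations is due to Gubinelli and Tindel \cite{GT10}, Gerasimovi\v{c}s and Hairer \cite{GH19} and Gerasimovi\v{c}s et al.\ \cite{GHN21}. Liang and Tang \cite{LT24} solved parabolic equations having both a Brownian term and a linear rough term. Global solutions, random dynamical systems and random attractors have been constructed by Hesse and Neam\c{t}u \cite{HN22} and by Blessing and Seitz \cite{BS24}. These results do not tell whether the law of a solution forgets its initial value.

Two separate theories address that question. For Markovian equations in infinite dimensions, Hairer and Mattingly \cite{HM06,HM08,HM11} proved unique ergodicity, and exponential convergence for the Navier--Stokes equations, under H\"ormander's condition. Their noise is additive and their drift is polynomial. Special structures have been treated since, such as multiplicative noise with a fixed finite-dimensional range \cite{DP18} and order-preserving equations \cite{BuS20}. For general multiplicative Brownian noise, H\"ormander's condition is shown in \cite{GH19} to yield densities of finite-dimensional projections. Kuksin et al.\ \cite{KNS20} proved exponential mixing for bounded degenerate noise, and Kuksin and Shirikyan \cite{KS25} allowed bounded stationary noise with rapidly fading memory.

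For fractional noise in finite dimensions, unique ergodicity was proved by Hairer \cite{Hai05}, Hairer and Ohashi \cite{HO07} and, in the rough hypoelliptic case, Hairer and Pillai \cite{HP13}. For rough multiplicative noise, Deya et al.\ \cite{DPT19} obtained the rate $t^{-1/8+\varepsilon}$ in total variation under ellipticity. Faster rates are known for additive noise when the drift is close to being contractive \cite{PR20,LS22}.

Here we consider the equation
\begin{equation}\label{intro}
du_t=[Lu_t+f(u_t)]dt+g(u_t)dB^H_t+h(u_t)\circ dW_t,\qquad u_0=\xi,
\end{equation}
in a Hilbert space, with finitely many independent noises and $H\in(\frac13,\frac12]$. This is the equation that motivates \cite{LT24}. We take the coefficients to be deterministic, autonomous and smooth, and we allow $g$ to be nonlinear. Thus the state space is infinite-dimensional, while the noise is degenerate, multiplicative, unbounded and polynomially correlated.

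Our main result, Theorem \ref{main}, states that \eqref{intro} has a unique stationary solution, whose marginal $\mu$ satisfies
\begin{equation*}
\mathcal W(\operatorname{Law}(u_t),\mu)\le C(1+\E V(\xi))e^{-ct}.
\end{equation*}
Here $\mathcal W$ is a bounded Wasserstein distance and $V$ is a Lyapunov function. The hypotheses are density of the Lie brackets, accessibility of one point, and pathwise bounds on $V$ and on the Lipschitz constant of the solution map. As an application, the Navier--Stokes equations on the two-dimensional torus with four forced modes remain exponentially ergodic when the forcing is fractional. To our knowledge, even uniqueness of the stationary solution is new for that equation, and the general theorem is new already for multiplicative Brownian noise.

The proof starts by writing the noise as $\zeta+\sum_n\eta_n$. The $\eta_n$ are small independent finite-dimensional Gaussian paths, one on each interval $[n,n+1]$, and the independent remainder $\zeta$ carries all the memory. We couple two solutions by keeping $\zeta$ and shifting the $\eta_n$. Since $\eta_n$ is small, a shift which contracts the two solutions can be computed from $\zeta$ \emph{before $\eta_n$ is drawn}. The shift is therefore predictable, although it uses almost all of the noise on $[n,n+1]$. This removes both the anticipating calculus of \cite{HM06} and the waiting times of \cite{Hai05}. The logarithm of the distance between the solutions is then bounded by a Birkhoff sum with negative mean, and a Gaussian decoupling inequality gives the rate.

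Several ingredients are borrowed. The contracting shift is the regularized inverse used in \cite{HM06,KNS20}. The passage from brackets to density of the range is a qualitative form of the arguments of \cite{HP13,FS13,GH19}. Splitting independent variables off a Gaussian process is a classical device, and the decoupling inequality is due to Chen et al.\ \cite{CDP15}.

Section \ref{S2} fixes the framework and recalls the solution theory. Section \ref{S3} constructs the splitting and the contracting shift. The main theorem is stated and proved in Section \ref{S4}, and the examples are treated in Section \ref{S5}.

\section{Preliminaries}\label{S2}
We collect all the noises in one two-sided process $B=(B^1,\dots,B^e)$. Its components are independent fractional Brownian motions with Hurst parameters $H_i\in(\frac13,\frac12]$. An index $i$ is called \emph{Brownian} if $H_i=\frac12$ and \emph{fractional} otherwise. Fix $\alpha\in(\frac13,\min_iH_i)$. Driving paths are considered modulo constants. We write $X_{s,t}:=X_t-X_s$, denote the time shift by $\theta_t$, and sum repeated indices over $1,\dots,e$. Unnumbered constants $c,C>0$ may change from line to line.

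\subsection{Functional analytic framework}
Let $(\HH,|\cdot|)$ be a real separable Hilbert space and let $L\le0$ be self-adjoint with compact resolvent. Let $\HH_\gamma$ be the space with norm $|(1-L)^\gamma\cdot|$, and put $\HH_\infty:=\bigcap_\gamma\HH_\gamma$. The embedding $\HH_1\subset\HH_0=\HH$ is compact. We call a map \emph{smooth} if it is $C^\infty$ and it and all its derivatives are bounded on bounded sets. The following assumption is always in force.

\begin{assumption}\label{A1}
For some $\lambda\in[0,1)$, the map $f:\HH_\gamma\to\HH_{\gamma-\lambda}$ is smooth for every $\gamma\ge0$. The maps $g_1,\dots,g_e:\HH_\gamma\to\HH_\gamma$ are smooth for every $\gamma\ge-1$.
\end{assumption}

Put $g_0(u):=Lu+f(u)$ and $[F,G]:=DG\,F-DF\,G$. Define sets of vector fields on $\HH_\infty$ by
\begin{equation*}
\mathfrak g_0:=\{g_1,\dots,g_e\},\qquad \mathfrak g_{n+1}:=\{[g_i,F]:0\le i\le e,\ F\in\mathfrak g_n\}.
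\end{equation*}
Each of these fields is smooth from $\HH_{\gamma+m}$ to $\HH_\gamma$ for some $m$ and all $\gamma\ge0$. By Jacobi's identity, the span of $\bigcup_{n\ge1}\mathfrak g_n$ is the derived algebra of the Lie algebra generated by $g_0,\dots,g_e$.

\subsection{Rough paths}
Let $\mathscr C[0,T]$ be the Polish space of geometric $\alpha$-H\"older rough paths $\X=(X,\mathbb X)$, that is, the closure of the lifts of smooth paths. Write $\mathscr C:=\mathscr C[0,1]$ and $|\X|_\alpha:=|X|_\alpha+|\mathbb X|_{2\alpha}^{1/2}$.

A \emph{control} is a Lipschitz path $k:[0,T]\to\R^e$, extended by $\dot k=0$ outside $[0,T]$. We put $\|k\|:=\|\dot k\|_{L^\infty}$ and denote the translation of $\X$ by $k$ by $\X+k$. The control is \emph{balanced} if $k^i_{0,T}=0$ for every fractional $i$.

For $\X\in\mathscr C$, let $N_\varepsilon(\X)$ be the least number of intervals in a partition of $[0,1]$ such that the homogeneous $1/\alpha$-variation of $\X$ on each interval is strictly less than $\varepsilon$. This function is upper semicontinuous.

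\begin{proposition}\label{fbm}
\begin{enumerate}[(i)]
\item Along a suitable sequence of dyadic partitions, the lifts of the piecewise linear interpolations of $B$ converge a.s.\ on bounded intervals to a rough path $\B$, whose law is shift invariant.
\item The law of $\B$ has full support in $\mathscr C[0,T]$.
\item On $[0,1]$ we have $\E\exp(|\B|_\alpha+N_\varepsilon(\B)^{4/3})<\infty$ for every $\varepsilon>0$.
\end{enumerate}
\end{proposition}

For (i), (ii) and the Gaussian tail of $|\B|_\alpha$, see \cite[Chapter 15]{FV10}. The rest of (iii) follows from the bound $\PP(N_\varepsilon(\B)>n)\le C\exp(-cn^{4\min_iH_i})$ of \cite{CLL13}. We use the limit in (i) to define the lift of every path for which it exists. Then the lift of $B+k$ is $\B+k$, simultaneously for all controls $k$.

Following \cite{FS13}, we call $\X\in\mathscr C$ \emph{truly rough} if
\begin{equation*}
\limsup_{t\downarrow s}\frac{|v\cdot X_{s,t}|}{(t-s)^{2\alpha}}=\infty,\qquad\forall s\in[0,1)\cap\mathbb Q,\quad\forall v\in\R^e\setminus\{0\}.
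\end{equation*}
Almost every $\B$ is truly rough. Indeed, the matrix $M_h:=(B^i_{s+(j-1)h,s+jh})_{i,j\le e}$ is a.s.\ invertible, and the family $h^{1/2}\|M_h^{-1}\|$, $h\le1$, is tight by self-similarity. Since $2\alpha>\frac12$, we have $h^{2\alpha}\|M_h^{-1}\|\to0$ a.s.\ along a sequence $h\downarrow0$.

\subsection{Mild solutions and their linearization}
Consider the rough evolution equation
\begin{equation}\label{eq}
u_t=e^{tL}\xi+\int_0^te^{(t-s)L}f(u_s)ds+\int_0^te^{(t-s)L}g_i(u_s)d\X^i_s .
\end{equation}
Equation \eqref{intro} means \eqref{eq} with $\X=\B$. An It\^o term in place of the Stratonovich one only changes $f$ by the usual correction. Parts (i) and (ii) of the next proposition are the local theory of \cite[Section 5]{GHN21} and \cite[Section 4]{GH19}. Part (iii) is the sewing estimate \cite[Theorem 4.5]{GHN21}, used in a space of high regularity where $e^{tL}$ can be expanded.

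\begin{proposition}\label{local}
For every $R$ there is $t_R>0$ such that the following hold for $|\xi|,|\X|_\alpha\le R$.
\begin{enumerate}[(i)]
\item Equation \eqref{eq} has a unique solution $u_t=\varphi_t(\X,\xi)$ on $[0,t_R]$ among controlled rough paths. The map $(\X,\xi)\mapsto u\in C([0,t_R],\HH)$ is bounded and Lipschitz.
\item For $t>0$ and every $\gamma$, the solution is bounded in $\HH_\gamma$ on $[t,t_R]$, uniformly in $(\X,\xi)$.
\item In every $\HH_\gamma$, uniformly for $\xi$ in bounded subsets of $\HH_\infty$, we have as $t\downarrow0$
\begin{equation*}
u_t=\xi+g_0(\xi)t+g_i(\xi)X^i_{0,t}+Dg_j(\xi)g_i(\xi)\mathbb X^{ij}_{0,t}+O(t^{3\alpha}).
\end{equation*}
\end{enumerate}
\end{proposition}

Write $\Phi:=\varphi_1$. Let $\mathcal D_R$ be the set of $(\X,\xi)\in\mathscr C\times\HH$ such that $|\X|_\alpha\le R$ and the solution exists and is bounded by $R$ on $[0,1]$. Iterating (i), we see that a uniform neighbourhood of $\mathcal D_R$ lies in $\mathcal D_{R+1}$ and that the solution map is Lipschitz on $\mathcal D_R$. Let $J_{s,t}$ be the propagator of the equation linearized along $u$, and put
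\begin{equation*}
J:=J_{0,1},\qquad Ak:=\int_0^1J_{s,1}g_i(u_s)\dot k^i_s\,ds .
\end{equation*}

\begin{proposition}\label{lin}
On $\mathcal D_R$, the operators $J_{s,t}:\HH\to\HH$ and $J:\HH\to\HH_1$ are uniformly bounded. The $\HH$-valued operators $J$ and $A$ are Lipschitz functions of $(\X,\xi)$ in operator norm. For $|v|+\|k\|\le c_R$,
\begin{equation}\label{taylor}
|\Phi(\X+k,\xi+v)-\Phi(\X,\xi)-Jv-Ak|\le C_R(|v|+\|k\|)^2 .
\end{equation}
\end{proposition}
\begin{proof}
Let $|v|+\|k\|\le1$. For a map $F$ put $F^\sharp(u,\rho,\varepsilon):=\int_0^1DF(u+s\varepsilon\rho)\rho\,ds$. Add to \eqref{eq} the equations
\begin{equation*}
d\rho=[L\rho+f^\sharp(u,\rho,\varepsilon)]dt+g_i^\sharp(u,\rho,\varepsilon)d\X^i+g_i(u+\varepsilon\rho)dk^i,\quad\rho_0=v,\qquad d\varepsilon=0 .
\end{equation*}
This system on $\HH\times\HH\times\R$ is driven by the joint lift of $\X$ and $k$, and it satisfies Assumption \ref{A1}.

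For $\varepsilon=0$, the solution $\rho^0$ is linear in $(v,k)$. We may therefore rescale $(\rho^0,k)$ after each application of Proposition \ref{local}(i), so that $\rho^0$ exists and is uniformly bounded on $[0,1]$. The same holds for any starting time. By Lipschitz dependence on the initial value of the last component, $\rho^\varepsilon$ exists for small $\varepsilon$ and $|\rho^\varepsilon_1-\rho^0_1|\le C|\varepsilon|$.

The identities $\rho^0_1=Jv+Ak$ and $u_1+\varepsilon\rho^\varepsilon_1=\Phi(\X+\varepsilon k,\xi+\varepsilon v)$ are classical for smooth $X$ and extend by continuity. This proves \eqref{taylor}. The other assertions are Proposition \ref{local}(i) and (ii) for the enlarged system.
\end{proof}

\section{Splitting and feedback}\label{S3}
This section prepares the coupling. We first isolate the part of the noise that will be modified, and then find a modification that brings two nearby solutions closer.

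\subsection{Splitting the noise}
For a compactly supported step function $\phi:\R\to\R^e$, let $q(\phi):=\operatorname{Var}\int\phi\cdot dB=\sum_iq_i(\phi^i)$. Recall that
\begin{equation}\label{q}
q_i(\psi)=c_i\int|\hat\psi(y)|^2|y|^{1-2H_i}dy,\qquad
q_i(\psi)=c_i'\iint\frac{|\psi(s)-\psi(t)|^2}{|s-t|^{2-2H_i}}ds\,dt,
\end{equation}
where the second formula holds for fractional $i$.

\begin{lemma}\label{split}
Let $E$ be a finite-dimensional Euclidean space of balanced controls on $[0,T]$. There is $\sigma_E>0$ with the following property. If $\sigma\le\sigma_E$, the variables $\eta_j$ are independent with law $N(0,\sigma^2I_E)$, and $t_{j+1}-t_j\ge T$ for $j\in\mathbb Z$, then the process $\eta:=\sum_j\eta_j(\cdot-t_j)$ satisfies
$\operatorname{Var}\int\phi\cdot d\eta\le q(\phi)/4$ for all $\phi$.
\end{lemma}
\begin{proof}
By \eqref{q} and the Cauchy--Schwarz inequality, every Lipschitz path $h$ with compactly supported derivative satisfies
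\begin{equation}\label{CM}
\Big|\int\phi\cdot dh\Big|^2\le Cq(\phi)\sum_i\int\big|\widehat{\dot h^i}(y)\big|^2|y|^{2H_i-1}dy .
\end{equation}
Take $h=\sum_ja_jk(\cdot-t_j)$ with $k\in E$ and finitely many $a_j\ne0$. For Brownian $i$, the last integral is $C\|\dot h^i\|_{L^2}^2$. For fractional $i$, the path $h^i$ itself can be taken compactly supported, because $k$ is balanced. The integral is then $C\int|\widehat{h^i}(y)|^2|y|^{2H_i+1}dy\le C\|h^i\|^2_{W^{1,2}}$. The translates do not overlap, so both bounds are at most $C_k\sum_ja_j^2$. By duality,
$\sum_j|\int\phi\cdot dk(\cdot-t_j)|^2\le C_kq(\phi)$. It remains to sum over an orthonormal basis of $E$.
\end{proof}

Given two independent processes $\eta,\tilde\eta$ of this kind, we can subtract their variance forms from $q$. Hence $B$ can be realized as
\begin{equation}\label{decomp}
B=\zeta+\eta+\tilde\eta,\qquad q/2\le q_\zeta\le q,
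\end{equation}
where $\zeta$ is a continuous centred Gaussian process with variance form $q_\zeta$, independent of $(\eta,\tilde\eta)$.

\begin{lemma}\label{dec}
\begin{enumerate}[(i)]
\item Adding a control on any bounded interval changes the law of $\zeta$, or of $B$, into an equivalent law, with a square-integrable density.
\item Let $\tau>0$, and let $\upsilon_0,\upsilon_1,\dots$ be random variables independent of each other and of $\zeta$. If $\Gamma_j\ge0$ is a Borel function of $\upsilon_j$ and of the increments of $\zeta$ on $[j\tau,(j+1)\tau]$, then
\begin{equation*}
\E\prod_{j<m}\Gamma_j\le\prod_{j<m}(\E\Gamma_j^4)^{1/4}.
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
For a control $h$ the integrals in \eqref{CM} are finite, because $\widehat{\dot h}\in L^2\cap L^\infty$. So $h$ lies in the Cameron--Martin spaces of $B$ and $\zeta$, which gives (i).

For (ii), we integrate out the $\upsilon_j$ and use Jensen's inequality, so we may assume that they are absent. Let $\phi_j$ be supported in $[j\tau,(j+1)\tau)$. For given $s,t$, at most two of the differences $\phi_j(s)-\phi_j(t)$ are nonzero. By the second formula in \eqref{q}, and by orthogonality for the Brownian components,
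\begin{equation*}
q_\zeta\Big(\sum_j\phi_j\Big)\le q\Big(\sum_j\phi_j\Big)\le2\sum_jq(\phi_j)\le4\sum_jq_\zeta(\phi_j).
\end{equation*}
By \cite[Theorem 1]{CDP15}, centred jointly Gaussian vectors $G_j$ whose joint covariance is at most $p$ times its block diagonal part satisfy $\E\prod_jF_j(G_j)\le\prod_j\|F_j(G_j)\|_{L^p}$ for $F_j\ge0$. This proves (ii) when each $\Gamma_j$ depends on finitely many increments. The general case follows by martingale and monotone convergence.
\end{proof}

\begin{lemma}\label{dense}
Let $\mathcal K$ be the countable group of piecewise linear controls on $[0,T]$, $T\in\mathbb N$, with dyadic nodes and rational slopes. If $\mathcal U\subset\mathscr C[0,T]$ is open and nonempty, then a.s.\ there is $k\in\mathcal K$ with $\B+k\in\mathcal U$.
\end{lemma}
\begin{proof}
This event has positive probability by Proposition \ref{fbm}(ii), and it is invariant under translations by $\mathcal K$. Smooth paths are dense in the Cameron--Martin space of $B|_{[0,T]}$, and $W^{1,2}$ embeds continuously in that space by \eqref{CM}. So $\mathcal K$ is dense in it. A set invariant under a dense set of Cameron--Martin translations has measure zero or one \cite[Section 2.5]{Bog98}.
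\end{proof}

The next lemma is a form of the classical reflection coupling. Let $r\in(0,\infty]$ and put $p(y):=e^{-|y|^2/2\sigma^2}\one_{|y|\le r}$ on $E$. For $k,y\in E$ and $\vartheta\in(0,1)$, define
\begin{equation*}
\Psi^r_k(y,\vartheta):=\begin{cases}
y,&|y|>r,\\
y+k,&|y|\le r\text{ and }\vartheta p(y)\le p(y+k)\quad\text{($k$ is \emph{accepted})},\\
-y,&\text{otherwise}\quad\text{($k$ is \emph{rejected})}.
\end{cases}
\end{equation*}

\begin{lemma}\label{refl}
If $\eta$ has law $N(0,\sigma^2I_E)$ and $\Theta$ is independent and uniform on $(0,1)$, then $\Psi^r_k(\eta,\Theta)$ has the same law as $\eta$.
\end{lemma}
\begin{proof}
Nothing changes outside the ball of radius $r$. Inside it, up to the Gaussian normalizing constant, the new density at $y$ is $\min\{p(y-k),p(y)\}+(p(-y)-p(k-y))^+$. This equals $p(y)$, since $p$ is even.
\end{proof}

\subsection{A contracting feedback}
\begin{assumption}\label{A2}
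There is a nonempty closed set $\OO\subset\HH$ such that:
\begin{enumerate}[(i)]
\item for all $T$, $\X\in\mathscr C[0,T]$ and $\xi\in\OO$, the solution exists on $[0,T]$ and stays in $\OO$;
\item (H\"ormander's condition) at every point $y=\varphi_t(\X,\xi)$ with $t>0$ and $\xi\in\OO$, the vectors
\begin{equation*}
g_i(y)\quad(i\text{ Brownian}),\qquad F(y)\quad(F\in\mathfrak g_n,\ n\ge1)
\end{equation*}
span a dense subspace of $\HH$.
\end{enumerate}
\end{assumption}

When all indices are Brownian, (ii) is the usual parabolic H\"ormander condition. Remark \ref{rem} explains the different role of the fractional indices.

If $\CC\subset\mathscr C$ is compact and $\mathcal B\subset\OO$ is bounded, then
\begin{equation}\label{unif}
\CC\times\mathcal B\subset\mathcal D_R\ \text{ for some }R,\qquad\varphi_t(\CC\times\mathcal B)\text{ is precompact for }t\in(0,1].
\end{equation}
Indeed, by Proposition \ref{local} these solutions are bounded for a short time, at the end of which they lie in a compact subset of $\OO$. From there we use (i) and continuity.

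Let $E_m$ be the space of balanced controls on $[0,1]$ that are constant on $[0,\frac12]$ and linear on dyadic intervals of length $2^{-m}$. We give it the norm $|k|:=\|\dot k\|_{L^2}$. The restriction $A_m$ of $A$ to $E_m$ depends on $\xi$ only through $y=u_{1/2}$. By starting the equation at time $\frac12$, it is defined and continuous for all $(\X,y)\in\mathscr C\times\OO$.

\begin{proposition}\label{range}
Let Assumption \ref{A2} hold. If $\X$ is truly rough, then $\bigcup_mA_mE_m$ is dense in $\HH$ for every $y\in\OO$.
\end{proposition}
\begin{proof}
Let $w$ be orthogonal to this space. For $F\in\bigcup_n\mathfrak g_n$, put $z^F_t:=\langle w,J_{t,1}F(u_t)\rangle$ on $(\frac12,1]$. Apply Proposition \ref{local}(iii) to the equation and its linearization, started at time $s$. Taylor's formula and the relation $X^i_{s,t}X^j_{s,t}=\mathbb X^{ij}_{s,t}+\mathbb X^{ji}_{s,t}$ give
\begin{equation*}
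F(u_t)=J_{s,t}\Big(F+[g_0,F](t-s)+[g_i,F]X^i_{s,t}+[g_i,[g_j,F]]\mathbb X^{ij}_{s,t}\Big)(u_s)+O((t-s)^{3\alpha}),
\end{equation*}
locally uniformly in $s$. Hence $z^F$ is continuous and
\begin{equation}\label{zF}
z^F_t-z^F_s=z_s^{[g_0,F]}(t-s)+z_s^{[g_i,F]}X^i_{s,t}+z_s^{[g_i,[g_j,F]]}\mathbb X^{ij}_{s,t}+O((t-s)^{3\alpha}).
\end{equation}

Suppose that $z^F$ is constant. Then $z_s^{[g_i,F]}X^i_{s,t}=O((t-s)^{2\alpha})$. True roughness and continuity yield $z^{[g_i,F]}=0$ for $i\ge1$. The same argument applied to $[g_j,F]$ yields $z^{[g_i,[g_j,F]]}=0$. Since $3\alpha>1$, \eqref{zF} now gives $z^{[g_0,F]}=0$ as well.

By the choice of $w$, the function $z^{g_i}$ is orthogonal to all dyadic step functions of mean zero on $[\frac12,1]$, and also to the constants if $i$ is Brownian. So it is constant, and it vanishes for Brownian $i$. By induction $z^F=0$ for $F\in\mathfrak g_n$, $n\ge1$. Taking $t=1$ and using H\"ormander's condition, we obtain $w=0$.
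\end{proof}

\begin{proposition}\label{feedback}
Let Assumption \ref{A2} hold. Let $\CC\subset\mathscr C$ be a compact set of truly rough paths, and let $\mathcal B\subset\OO$ be bounded. There are a space $E=E_m$, a continuous map $\mathcal R:\mathscr C\times\OO\to\mathcal L(\HH,E)$ and a constant $C_1$ such that the following holds for all small $r>0$. Put $\CC_r:=\CC+\{k\in E:|k|\le r\}$. If
\begin{equation*}
\Z\in\CC_r,\qquad\eta\in E,\ |\eta|\le r,\qquad\xi\in\mathcal B,\ \bar\xi\in\OO,\ |\bar\xi-\xi|\le r,
\end{equation*}
then the control $k:=\mathcal R(\Z,\xi)(\bar\xi-\xi)$, which does not depend on $\eta$, satisfies
\begin{equation}\label{contr}
|k|\le C_1|\bar\xi-\xi|,\qquad|\Phi(\Z+\eta+k,\bar\xi)-\Phi(\Z+\eta,\xi)|\le e^{-1}|\bar\xi-\xi| .
\end{equation}
\end{proposition}
\begin{proof}
Put $T_m:=(I+mA_mA_m^*)^{-1}$ and $\mathcal R:=-mA_m^*T_mJ$, so that $J+A\mathcal R=T_mJ$. We have
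\begin{equation*}
|T_mw|^2\le\langle T_mw,w\rangle=\min_{k\in E_m}\big(|w-A_mk|^2+m^{-1}|k|^2\big).
\end{equation*}
The right side is continuous in $(\X,y,w)\in\CC\times\OO\times\HH$. By Proposition \ref{range} it decreases to zero as $m\to\infty$, and by Dini's theorem it does so uniformly on compact sets.

For $(\X,\xi)\in\CC\times\mathcal B$ and $|v|\le1$, the points $y=u_{1/2}$ and $w=Jv$ stay in compact sets, by \eqref{unif} and Proposition \ref{lin}. Hence we can fix $m$ such that $\|J+A\mathcal R\|\le\frac14$ on $\CC\times\mathcal B$. The maps $J$, $A$ and $\mathcal R$ are bounded and Lipschitz in a uniform neighbourhood of this set. Therefore
\begin{equation*}
\|J(\Z+\eta,\xi)+A(\Z+\eta,\xi)\mathcal R(\Z,\xi)\|\le\tfrac14+Cr .
\end{equation*}
Together with \eqref{taylor}, this gives \eqref{contr} for small $r$.
\end{proof}

\section{Ergodicity of semilinear rough SPDEs}\label{S4}
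From now on $u_t=\varphi_t(\B,\xi)$. As in \cite{Hai05}, the initial value may depend on the past of the noise.

\begin{definition}
An $\OO$-valued random variable $\xi$ is \emph{admissible} if it is conditionally independent of $B$ given $(B_s)_{s\le0}$. The solution starting from an admissible $\xi$ is \emph{stationary} if $(u_t,\theta_tB)$ has the law of $(\xi,B)$ for every $t\ge0$.
\end{definition}

Up to equality in law, an admissible $\xi$ is a Borel function of $(B_s)_{s\le0}$ and of a random variable independent of $B$. In particular, $u_t$ is then admissible for $\theta_tB$. For probability measures on $\HH$, let $\mathcal W$ be the infimum of $\E(|y-\bar y|\wedge1)$ over their couplings $(y,\bar y)$. This distance metrizes weak convergence.

\begin{assumption}\label{A3}
\begin{enumerate}[(i)]
\item (A priori bounds) There are $\kappa\in(0,1)$, an upper semicontinuous function $K:\mathscr C\to[0,\infty)$ with $\E K(\B)^2<\infty$, and a Borel function $V:\OO\to[0,\infty)$ which is bounded precisely on the bounded subsets of $\OO$, such that for all $\X\in\mathscr C$ and $\xi,\bar\xi\in\OO$,
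\begin{align}
V(\varphi_t(\X,\xi))&\le\kappa V(\xi)+K(\X),\qquad t\in[\tfrac12,1],\label{lyap}\\
|\Phi(\X,\xi)-\Phi(\X,\bar\xi)|&\le e^{V(\xi)+V(\bar\xi)+K(\X)}|\xi-\bar\xi| .\label{lip}
\end{align}
\item (Accessibility) There is $u_*\in\OO$ with the following property. For every bounded $\mathcal B\subset\OO$ and $\varepsilon>0$, there are $T\in\mathbb N$ and controls $(k^\xi)_{\xi\in\mathcal B}$ on $[0,T]$, whose differences are balanced, such that $|\varphi_T(k^\xi,\xi)-u_*|<\varepsilon$.
\end{enumerate}
\end{assumption}

The balance requirement is void if all indices are Brownian, or if one control serves all $\xi\in\mathcal B$.

\begin{theorem}\label{main}
Let Assumptions \ref{A1}, \ref{A2} and \ref{A3} hold. Then there is a stationary solution, and its joint law with $B$ is unique. If $\mu$ is its marginal, then $\mathcal W(\operatorname{Law}(u_t),\mu)\to0$ for every admissible initial value $\xi$. If moreover
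\begin{equation}\label{expmom}
\E e^{c_0K(\B)}<\infty\quad\text{for some }c_0>0,
\end{equation}
then there are $c,C>0$ such that for every admissible $\xi$,
\begin{equation}\label{rate}
\mathcal W(\operatorname{Law}(u_t),\mu)\le C(1+\E V(\xi))e^{-ct},\qquad\forall t\ge0 .
\end{equation}
\end{theorem}

\subsection{Construction of the coupling}
The order in which the parameters are chosen matters. None of them depends on the initial values.

\medskip\noindent\emph{Step 1: parameters of the feedback.}
Put $C_0:=5/(1-\kappa)$. Choose $M\ge1$ so large that, with $R:=M/(1-\kappa)$, we have $V\le R$ on the unit ball of $\OO$ around $u_*$ and
\begin{equation}\label{small}
\E\big[(3R+3C_0K(\B))\one_D\big]<\tfrac18
\end{equation}
for $D=\{K(\B)\ge M\}$. This is possible because $R\le K(\B)/(1-\kappa)$ on $D$. By inner regularity, there is a compact set $\CC\subset\{K<M\}$ of truly rough paths such that \eqref{small} also holds for $D=\{\B\notin\CC\}$. Apply Proposition \ref{feedback} to $\CC$ and $\{V\le2R\}$ to obtain $E,\mathcal R,C_1$ and $r\le1$. Since $\{K<M\}$ is open, we may assume that $\CC_{2r}\subset\{K<M\}$.

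We shall use \eqref{decomp} with $\eta=\sum_{n\in\mathbb Z}\eta_n(\cdot-n)$ and $\eta_n\sim N(0,\sigma^2I_E)$. The joint law of $(B,\eta)$ does not depend on the later choice of $\tilde\eta$. Let $\Theta_n$ be uniform on $(0,1)$ and independent of everything else. Write $\B_n\in\mathscr C$ for the restriction of $\theta_n\B$, and put
\begin{equation*}
K_n:=K(\B_n),\qquad D_n:=\{\B_n\notin\CC\}\cup\{|\eta_n|>r\}.
\end{equation*}
Choose $\sigma\in(0,\sigma_E]$ so small that \eqref{small} holds for $D=D_0$. Next, for $\delta\in(0,r]$, put
\begin{equation*}
s_n:=\min\Big\{\big|r-|\eta_n|\big|,\ \frac{\sigma^2}{r}\log\frac1{\Theta_n}\Big\},\qquad b_n:=\log^+\frac{C_1\delta}{s_n}.
\end{equation*}
If $|\eta_n|\le r$, then every $k$ with $|k|\le s_n$ is accepted in $\Psi_k^r(\eta_n,\Theta_n)$. Indeed, $|\eta_n+k|\le r$ and $|\eta_n+k|^2-|\eta_n|^2\le2r|k|$. Since $\PP(s_n\le x)\le Cx$, we have $\E e^{b_n/2}<\infty$. Fix $\delta$ so small that $\E[(1+b_n)\one_{b_n>0}]<\frac18$. Then
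\begin{equation}\label{chi}
\chi_n:=1-(3R+3C_0K_n)\one_{D_n}-(1+b_n)\one_{b_n>0}\qquad\text{satisfies}\qquad\E\chi_n>\tfrac34 .
\end{equation}
The sequence $(\B_n,\eta_n,\Theta_n)$ is stationary and ergodic, because the correlations of its underlying Gaussian variables tend to zero. So we can fix $a>0$ such that each of the events
\begin{equation*}
\Omega^-_n:=\Big\{2\sum_{j\ge1}\kappa^{j-1}K_{n-j}\le a\Big\},\qquad
\Omega^+_n:=\Big\{\sum_{j=0}^{m-1}\chi_{n+j}\ge\frac m2-a\ \text{ for all }m\ge0\Big\}
\end{equation*}
has probability at least $\frac34$.

\medskip\noindent\emph{Step 2: parameters of the steering.}
Let $\mathcal B:=\{V\le R+a+1\}$. The zero control maps $\mathcal B$ in unit time into a compact subset of $\OO$. Apply Assumption \ref{A3}(ii) to this subset, and use continuity and a finite covering. We obtain $T\in\mathbb N$, finitely many controls $k^1,k^2,\dots$ on $[0,T]$ with balanced differences $h^j:=k^j-k^1$, a neighbourhood $\mathcal U\subset\mathscr C[0,T]$ of the lift of $k^1$, and a Borel map $h:\mathcal B\to\{h^j\}$ such that
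\begin{equation}\label{steer}
|\varphi_T(\X+h(\xi),\xi)-u_*|<\tfrac12\delta e^{-a},\qquad\forall\X\in\mathcal U,\quad\forall\xi\in\mathcal B .
\end{equation}
Put $h=0$ outside $\mathcal B$. Let $\tilde E$ be the span of the $h^j$, with any Euclidean norm.

Let $\ell$ be a large integer, to be chosen last, and put $\tau:=2\ell+T$. The $j$th \emph{block} is $[j\tau,(j+1)\tau]$ and its \emph{window} is $[j\tau+\ell,j\tau+\ell+T]$. In \eqref{decomp} we take $\tilde\eta=\sum_j\tilde\eta_j(\cdot-j\tau-\ell)$, where $\tilde\eta_j\sim N(0,\sigma_{\tilde E}^2I_{\tilde E})$. Let $\tilde\Theta_j$ be further independent uniform variables. Denote by $\Omega^0$ the event that $\theta_\ell\B\in\mathcal U$ and that every $h^j$ is accepted in $\Psi^\infty_{h^j}(\tilde\eta_0,\tilde\Theta_0)$. We claim that
\begin{equation}\label{p0}
p_0:=\PP(\Omega^-_\ell\cap\Omega^0\cap\Omega^+_{\ell+T})\quad\text{is positive and does not depend on }\ell .
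\end{equation}

The joint law of $\theta_\ell B$, $(\eta_{\ell+n},\Theta_{\ell+n})_n$ and $(\tilde\eta_0,\tilde\Theta_0)$ does not depend on $\ell$, which gives the second assertion. By Lemma \ref{dense}, there is a deterministic $k\in\mathcal K$ such that $\Omega^-_\ell\cap\Omega^+_{\ell+T}\cap\{\theta_\ell\B+k\in\mathcal U\}$ has positive probability. Adding $k(\cdot-\ell)$ to $\zeta$ does not affect $\Omega^-_\ell$ or $\Omega^+_{\ell+T}$. By Lemma \ref{dec}(i), the probability therefore stays positive when $k$ is replaced by $0$. Finally, given all the other variables, every $h^j$ is accepted when $\tilde\Theta_0$ is small enough. This proves \eqref{p0}.

\medskip\noindent\emph{Step 3: the two solutions.}
Realize two admissible initial values $\xi,\bar\xi$ as functions of $(B_s)_{s\le0}$ and of additional independent variables. We construct $u$ and $\bar u$ recursively. Put
\begin{equation*}
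Y_n:=\log^+\frac{\delta}{|u_n-\bar u_n|},\qquad U_n:=(V(u_n)-R)^++(V(\bar u_n)-R)^+,\qquad Z_n:=Y_n-C_0U_n .
\end{equation*}
The $j$th block is called \emph{high} if $Z_{j\tau}>\sqrt\ell$, and \emph{low} otherwise.

\begin{itemize}
\item \emph{Steering.} On the window $[n,n+T]$ of a low block $j$, the solution $u$ is driven by $B$ with $\tilde\eta_j$ replaced by $\Psi^\infty_{h(u_n)}(\tilde\eta_j,\tilde\Theta_j)$. The solution $\bar u$ is driven in the same way, with $h(\bar u_n)$ in place of $h(u_n)$.
\item \emph{Ordinary steps.} On every other interval $[n,n+1]$, the solution $u$ is driven by $\B_n$. Put $\Z_n:=\B_n-\eta_n$. The step is \emph{active} if $Y_n>0$, $U_n\le R$ and $\Z_n\in\CC_r$. In an active step, $\bar u$ is driven by
\begin{equation*}
\Z_n+\Psi^r_{k_n}(\eta_n,\Theta_n),\qquad k_n:=\mathcal R(\Z_n,u_n)(\bar u_n-u_n).
\end{equation*}
In an inactive step, $\bar u$ is driven by $\B_n$.
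\end{itemize}

To identify the marginals, first reveal $\zeta$, the variables with negative indices, and $\xi,\bar\xi$. Then proceed in time. Reveal $(\tilde\eta_j,\tilde\Theta_j)$ just before the $j$th window, and $(\eta_n,\Theta_n)$ at step $n$. The rough path $\Z_n$ is the lift of $\zeta+\tilde\eta$ on $[n,n+1]$, so it is known before $\eta_n$. Thus every shift is known before the variable to which it is applied.

By Lemma \ref{refl}, each modified variable has its original law, conditionally on everything revealed earlier. Consequently, the two initial values together with their driving paths have the laws of $(\xi,B)$ and $(\bar\xi,B)$. This remains true if all modifications are stopped at a time $m\tau$.

If $u_n=\bar u_n$ at the end of an ordinary step or of a window, the two solutions agree from then on. The inequalities below are then read with $Y=Z=\infty$.

\subsection{A pathwise estimate of the distance}
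\begin{lemma}\label{step}
In an ordinary step we have $U_{n+1}\le\kappa U_n+2K_n\one_{D_n}$ and
\begin{equation*}
Z_{n+1}\ge Z_n+\chi_n-\one_{Y_n=0}.
\end{equation*}
\end{lemma}
\begin{proof}
Since $R=\kappa R+M$, \eqref{lyap} gives
\begin{equation}\label{trunc}
(V(\Phi(\X,\xi))-R)^+\le\kappa(V(\xi)-R)^++(K(\X)-M)^+ .
\end{equation}
The path driving $\bar u$ either equals $\B_n$ or lies in $\CC_{2r}\subset\{K<M\}$. Also $K_n<M$ outside $D_n$. This proves the bound on $U_{n+1}$, and hence
\begin{equation}\label{dU}
C_0(U_n-U_{n+1})\ge5U_n-2C_0K_n\one_{D_n}.
\end{equation}
If $Y_n=0$, then $Y_{n+1}\ge Y_n$ and we are done. If $Y_n>0$, there are three cases.

(a) The step is active and $k_n$ is accepted. Then $Y_{n+1}\ge Y_n+1$ by \eqref{contr}.

(b) The step is active and $k_n$ is rejected. Then $C_1|u_n-\bar u_n|\ge|k_n|>s_n$, so $0<Y_n\le b_n$. Hence $Y_{n+1}\ge0\ge Y_n+1-(1+b_n)\one_{b_n>0}$.

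(c) The step is inactive, or $|\eta_n|>r$. Then both solutions are driven by $\B_n$, and \eqref{lip} gives
\begin{equation*}
Y_{n+1}\ge Y_n+1-(1+2R+U_n+K_n).
\end{equation*}
On $D_n$, the bracket is at most $U_n+3R+K_n$. Outside $D_n$ we have $\Z_n\in\CC_r$ and $K_n<R$, so this case requires $U_n>R$, and the bracket is at most $5U_n$.

In all three cases,
$Y_{n+1}\ge Y_n+1-5U_n-(3R+K_n)\one_{D_n}-(1+b_n)\one_{b_n>0}$. Adding \eqref{dU} completes the proof.
\end{proof}

\begin{proposition}\label{coupling}
If $\ell$ is large enough, there is a stationary ergodic sequence $(\Xi_j)$ of integrable variables, not depending on $\xi,\bar\xi$, such that $\E\Xi_0>0$ and
\begin{equation}\label{path}
|u_{m\tau}-\bar u_{m\tau}|\wedge1\le\exp\Big(2C_0(V(\xi)+V(\bar\xi))-\sum_{j<m}\Xi_j\Big),\qquad\forall m\ge0 .
\end{equation}
Under \eqref{expmom}, we also have $\PP(\sum_{j<m}\Xi_j\le\frac23m\E\Xi_0)\le e^{-cm}$.
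\end{proposition}
\begin{proof}
We bound from below the increment of $Z_n':=Y_n-2C_0U_n$ over the block $[0,\tau]$.

For $n$ outside the window, put $\tilde K_n:=K_n$. For $[n,n+1]$ inside it, let $\tilde K_n$ be the largest value of $K$ on this interval among the paths $\B+h^j(\cdot-\ell)$ and $\B-2\tilde\eta_0(\cdot-\ell)$. The last path has the law of $\B$. By Lemma \ref{dec}(i) and the Cauchy--Schwarz inequality, $\E\tilde K_n$ is bounded uniformly in $n$ and $\ell$, and $\tilde K_n$ has an exponential moment under \eqref{expmom}. By \eqref{trunc} and Lemma \ref{step},
\begin{equation}\label{Q}
U_\tau\le\kappa^\tau U_0+Q,\qquad Q:=2\sum_{n=0}^{\tau-1}\kappa^{\tau-1-n}\tilde K_n,\qquad\sup_\ell\E Q<\infty .
\end{equation}
We assume that $\kappa^\ell\ell\le1$ and $\kappa^\tau\le\frac14$.

\emph{High block.} Let $\Omega^{\rm h}$ be the event that $\sum_{j=0}^{n-1}\chi_j\ge-\sqrt\ell$ for all $n\le\tau$. On this event, Lemma \ref{step} gives inductively $Y_n\ge Z_n>0$ for $n\le\tau$. Off this event, the indicator in that lemma costs at most $\tau$. Together with \eqref{Q}, we get
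\begin{equation}\label{high}
Z'_\tau\ge Z'_0+\sum_{n=0}^{\tau-1}\chi_n-\tau\one_{(\Omega^{\rm h})^c}-C_0Q .
\end{equation}

\emph{Low block.} Now $Z_0'\le\sqrt\ell-C_0U_0$, so \eqref{Q} gives
\begin{equation*}
Z'_\tau\ge Z'_0+Y_\tau+\tfrac12C_0U_0-\sqrt\ell-2C_0Q .
\end{equation*}
Define $\Omega^{\rm s}$ like the event in \eqref{p0}, but keep only $j\le\ell$ in $\Omega^-_\ell$ and only $m\le\ell$ in $\Omega^+_{\ell+T}$. This event depends only on the variables of the block, and $\PP(\Omega^{\rm s})\ge p_0$.

Suppose that $\Omega^{\rm s}$ occurs and $U_0\le\ell$. Then $U_\ell\le a+1$, so $u_\ell,\bar u_\ell\in\mathcal B$. By \eqref{steer}, $U_{\ell+T}=0$ and $Z_{\ell+T}=Y_{\ell+T}>a$. Lemma \ref{step} gives inductively $Y_{\ell+T+m}\ge Z_{\ell+T+m}>m/2$ for $m\le\ell$. In particular $Y_\tau\ge\ell/2$. If instead $U_0>\ell$, then $\frac12C_0U_0\ge\ell/2$. In every low block, therefore,
\begin{equation}\label{low}
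Z'_\tau\ge Z'_0+\tfrac\ell2\one_{\Omega^{\rm s}}-\sqrt\ell-2C_0Q .
\end{equation}

\emph{Conclusion.} By \eqref{high} and \eqref{low}, we always have $Z'_\tau\ge Z'_0+\Xi_0$, where
\begin{equation*}
\Xi_0:=\frac\ell2\one_{\Omega^{\rm s}}-\sqrt\ell-2C_0Q-\tau\one_{(\Omega^{\rm h})^c}-\Big(\frac\ell2-\sum_{n=0}^{\tau-1}\chi_n\Big)^+ .
\end{equation*}
By \eqref{chi} and the ergodic theorem, a.s.\ and in $L^1$, the last two terms have expectation $o(\ell)$. Hence $\liminf_{\ell\to\infty}\E\Xi_0/\ell\ge p_0/2$, and we fix $\ell$ with $\E\Xi_0>0$.

Define $\Xi_j$ in the same way on the $j$th block. This sequence is stationary and ergodic for the same reason as $(\chi_n)$. Summing over blocks gives $Y_{m\tau}\ge Z'_{m\tau}\ge-2C_0U_0+\sum_{j<m}\Xi_j$. Since $|u_n-\bar u_n|\wedge1\le e^{-Y_n}$, this proves \eqref{path}.

Under \eqref{expmom}, $|\Xi_0|$ has an exponential moment. So for small $s>0$ the variables $\Gamma_j:=\exp(-s(\Xi_j-\frac23\E\Xi_0))$ satisfy $\E\Gamma_j^4<1$. Lemma \ref{dec}(ii) applies, with $\upsilon_j$ consisting of $\tilde\eta_j,\tilde\Theta_j$ and the $\eta_n,\Theta_n$ of the $j$th block. Markov's inequality gives the last assertion.
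\end{proof}

\subsection{Existence, uniqueness and rate of convergence}
\begin{proof}[Proof of Theorem \ref{main}]
For $s\ge1$, divide $[0,s]$ into $\lceil s\rceil$ equal intervals. Iterating \eqref{lyap}, we get
\begin{equation}\label{Vs}
V(u_s)\le\kappa^sV(\xi)+Q_s,\qquad Q_s=\sum_{j<\lceil s\rceil}\kappa^jK^{(j)},
\end{equation}
where each $K^{(j)}$ has the law of $K(\B)$. Thus $\sup_s\E Q_s<\infty$. Under \eqref{expmom}, convexity gives $\sup_s\E e^{c_0(1-\kappa)Q_s}<\infty$.

\emph{Existence.} Take a deterministic $\xi$. By \eqref{Vs} at time $t-1$ and \eqref{unif}, the laws of $(u_t,\theta_t\B)$, $t\ge2$, are tight. The semiflow $(\xi,\X)\mapsto(\varphi_t(\X,\xi),\theta_t\X)$ is continuous, so any limit point of the time averages of these laws is invariant.

Admissibility means that $\E[\psi(\xi)F(B)]=0$ for all bounded continuous $\psi$ and all bounded Borel $F$ with $\E[F(B)\mid(B_s)_{s\le0}]=0$. This property passes to the limit, since the law of the noise is fixed and $F$ can be approximated in $L^1$ by continuous functions. So there is a stationary solution $\bar u$. Letting $s\to\infty$ in \eqref{Vs}, after truncating $V$, shows that $\E V(\bar u_0)<\infty$.

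\emph{Convergence.} Put $\beta:=\E\Xi_0/3$. Write a large $t$ as $s+m\tau$ with $s\in[t/2,t/2+\tau)$. Apply Proposition \ref{coupling} to the admissible initial values $u_s$ and $\bar u_s$. This gives
\begin{equation*}
\mathcal W(\operatorname{Law}(u_t),\mu)\le e^{-\beta m}+\PP\Big(\sum_{j<m}\Xi_j\le2\beta m\Big)+\PP\Big(V(u_s)>\frac{\beta m}{4C_0}\Big)+\PP\Big(V(\bar u_s)>\frac{\beta m}{4C_0}\Big).
\end{equation*}
The right side tends to zero by the ergodic theorem and \eqref{Vs}. Under \eqref{expmom}, the second term is at most $e^{-cm}$. The third is at most $C\kappa^s\E V(\xi)+Ce^{-cm}$ by \eqref{Vs}, and the fourth is bounded likewise. This proves \eqref{rate}.

\emph{Uniqueness.} Couple two stationary solutions up to time $m\tau$, and give them the same noise increments afterwards. By \eqref{path}, $|u_{m\tau}-\bar u_{m\tau}|\to0$ in probability. By stationarity, the joint law of the initial value and $(B_t)_{t\ge0}$ is the same for both solutions. This law determines that of $(u_s,(\theta_sB)|_{[-s,\infty)})$ for every $s$. Using stationarity again, it determines the law of $(u_0,B)$.
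\end{proof}

\begin{remark}\label{rem}
Assumptions \ref{A2}(ii) and \ref{A3}(ii) treat the fractional indices differently from the Brownian ones, and some such distinction is necessary. On the annulus $1\le\varrho\le2$ in $\R^2$, consider in polar coordinates
\begin{equation*}
d\varrho=(3-2\varrho)dt+(\varrho-1)(2-\varrho)\circ dW,\qquad d\vartheta=dB^H,\qquad H<\tfrac12 .
\end{equation*}
The noise is elliptic in the interior, and every point of radius $\frac32$ is accessible by unrestricted controls. Yet from a deterministic starting point $|\E e^{i\vartheta_t}|=e^{-t^{2H}/2}$, so \eqref{rate} fails.

Note also that \eqref{rate} concerns laws averaged over the past of the noise. Time correlations of the stationary solution may decay only polynomially, as they do for the fractional Ornstein--Uhlenbeck process.
\end{remark}

\section{Two examples}\label{S5}
In both examples $\HH$ is a Sobolev space $H^s$ on the torus $\mathbb T^n=(\R/2\pi\mathbb Z)^n$ with $s>n/2+2$, and $L$ is a positive multiple of the Laplacian. Then $\HH_\gamma=H^{s+2\gamma}$, and Assumption \ref{A1} holds by the usual product and composition rules. The changes of variables below are classical for smooth $X$, and extend to rough paths by Proposition \ref{local}.

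\subsection{Reaction-diffusion systems with multiplicative noise}
For $u_t:\mathbb T^n\to\R^d$ and $C^\infty$ functions $f,g_i$, consider
\begin{equation}\label{rd}
du_t(x)=[\Delta u_t(x)+f(u_t(x))]dt+g_i(x,u_t(x))d\B^i_t .
\end{equation}
Let $\mathcal T:=\{1,\cos x_j,\sin x_j:j\le n\}$, and put $P_a(y):=a-(a\cdot y)y$ for $a,y\in\R^d$.

\begin{theorem}
Assume one of the following.
\begin{enumerate}[(a)]
\item (Nonlinear noise) Let $d\ge2$ and $\OO=\{\xi\in\HH:\|\xi\|_{L^\infty}\le1\}$. For $|y|=1$ we have $y\cdot g_i(x,y)=0$ and $y\cdot f(y)<0$. The span of the $g_i$ contains $\rho(x)P_a(y)$ for all $\rho\in\mathcal T$ and $a\in\R^d$.
\item (Affine noise) Let $\OO=\HH$ and $g_i(x,y)=G_i(x)y+b_i(x)$. The map $f$ is a cubic polynomial with $w\cdot Df(y)w\le(C-c|y|^2)|w|^2$. The span of the $g_i$ contains the constant vectors and the fields $\cos(x_j)y$ and $\sin(x_j)y$, $j\le n$.
\end{enumerate}
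Then \eqref{rd} has a unique stationary solution in $\OO$, and \eqref{rate} holds with $V(\xi)=\log(1+|\xi|)$.
\end{theorem}

The fields $g_i$ need not commute, and no comparison principle is assumed. Case (b) has the linear rough term of \cite{LT24} and includes $f(y)=y-|y|^2y$.

\begin{proof}
In this proof, $|\cdot|$ applied to values of functions is the Euclidean norm.

\emph{A priori bounds.} In case (a) the closed unit ball is invariant, by the maximum principle for $|u|^2$ and smooth approximation of $\X$. We may thus assume that $f$ and $g_i$ have compact support in that case.

Consider an interval, starting at $t_0$, on which the $1/\alpha$-variation of $\X$ is less than a small constant $\varepsilon$. Let $\phi_t(x,\cdot)$ be the flow of $dy=g_i(x,y)d\X^i$ from time $t_0$. In case (a), $\phi_t-\mathrm{id}$ and each of its derivatives in $(x,y)$ is $O(\varepsilon)$. In case (b), $\phi_t$ is affine in $y$ and the same bounds hold for the coefficients of $\phi_t-\mathrm{id}$. See \cite[Chapters 10 and 11]{FV10}. Writing $u_t=\phi_t(\cdot,v_t)$, we get
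\begin{equation}\label{v}
\partial_tv=(D\phi)^{-1}(\Delta u+f(u))=\Delta v+F_2(\nabla v,\nabla v)+F_1\nabla v+F_0,
\end{equation}
where the $F_j$ are functions of $(t,x,v)$, smooth in $(x,v)$ with bounds independent of $\X$. Let $w$ solve the linearization of \eqref{v}, and write $\square:=\partial_t-\Delta$.

In case (a), $|v|\le1$, and $F_2$ and its first derivatives are $O(\varepsilon)$. For small $\varepsilon$,
\begin{equation*}
\square|v|^2\le C-|\nabla v|^2,\qquad\square|w|^2\le-|\nabla w|^2+C(1+\varepsilon|\nabla v|^2)|w|^2 .
\end{equation*}
Put $\omega:=32+|v|^2$. The cross term in $\square(\omega|w|^2)$ is at most $8|\nabla v||w||\nabla w|\le32|\nabla w|^2+\frac12|\nabla v|^2|w|^2$. The gradient $\nabla v$ solves the linearized equation with an additional source $O(1+|\nabla v|^2)$. For small $\varepsilon$ we conclude that
\begin{equation*}
\square(\omega|w|^2)\le\big(C-\tfrac14|\nabla v|^2\big)|w|^2,\qquad\square(\omega|\nabla v|^2)\le C-\tfrac18|\nabla v|^4 .
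\end{equation*}

In case (b), $F_2=0$ and $F_1$ is independent of $v$. Since $|Df(y)|\le C(1+|y|^2)$, conjugation by $D\phi=I+O(\varepsilon)$ preserves the dissipativity of $Df$, up to the values of the constants. Hence
\begin{equation*}
\square|w|^2\le C|w|^2,\qquad\square|v|^2\le C-c|v|^4 .
\end{equation*}

By the maximum principle, in both cases $\|w_t\|_{L^\infty}\le C\|w_{t_0}\|_{L^\infty}$. Moreover, $C(t-t_0)^{-1/2}$ bounds $\|\nabla v_t\|_{L^\infty}$ in case (a) and $\|v_t\|_{L^\infty}$ in case (b). Linear parabolic regularity now bounds every spatial derivative of $v_t$ by $C(t-t_0)^{-C}$, and every spatial derivative of $w_t$ by $C(t-t_0)^{-C}\|w_{t_0}\|_{L^\infty}$. In particular, solutions are global.

We can take $t-t_0=c(1+|\X|_\alpha)^{-1/\alpha}$ in these smoothing bounds, and cover $[0,t_0]$ by $N_\varepsilon(\X)$ intervals of the above kind. As $\OO$ is convex, we obtain for $t\in[\frac12,1]$
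\begin{equation}\label{rdb}
\|u_t\|_{\HH}\le(2+|\X|_\alpha)^C,\qquad\|u_t-\bar u_t\|_{\HH}\le(2+|\X|_\alpha)^Ce^{CN_\varepsilon(\X)}\|\xi-\bar\xi\|_{L^\infty}.
\end{equation}
So Assumption \ref{A3}(i) holds with $K=C(N_\varepsilon+|\cdot|_\alpha)$, and \eqref{expmom} follows from Proposition \ref{fbm}(iii).

\emph{H\"ormander's condition.} In case (b) we have $[\psi(x)a,\rho(x)y]=\rho\psi a$. Since $\cos^2x_1+\sin^2x_1=1$, the derived algebra contains all $\R^d$-valued trigonometric polynomials, including the constants.

In case (a), for a unit vector $a$ orthogonal to $b$, direct computation gives
\begin{equation*}
[P_a,P_b](y)=(a\cdot y)b-(b\cdot y)a,\qquad[\rho P_a,[P_a,\psi P_b]]=\rho\psi P_b .
\end{equation*}
So the derived algebra contains $u\mapsto(I-uu^\top)b(x)$ for every trigonometric polynomial $b$. These vectors are dense whenever $\|u\|_{L^\infty}<1$.

This last condition holds at positive times. Suppose that $|u_t(x)|=1$ with $t>0$. Then $u\cdot\Delta u\le0$ at $(t,x)$. Since $\phi$ preserves the ball and the sphere, the first equality in \eqref{v} shows that $\partial_t|v|^2$ is there a positive multiple of $u\cdot(\Delta u+f(u))<0$. This contradicts the bound $|v|\le1$ at earlier times.

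\emph{Accessibility.} We use one control of constant speed. By \eqref{rdb}, it suffices to show convergence in $L^\infty$ to a constant equilibrium $u_*$, uniformly on bounded sets.

In case (b), add the forcing $-f(u_*)$, where $u_*\in\R^d$ is large. Integrating $Df$ along a segment gives
\begin{equation*}
(y-u_*)\cdot(f(y)-f(u_*))\le(C-c|u_*|^2/4)|y-u_*|^2\le-|y-u_*|^2,
\end{equation*}
and the maximum principle applies to $|u-u_*|^2$.

In case (a), add $\Lambda P_a$, where $|a|=1$. Choose $\varepsilon'>0$ such that $w\cdot DP_a(y)w\le-\frac12|w|^2$ on the convex cap $\{|y|\le1,\ a\cdot y\ge1-\varepsilon'\}$. Since $a\cdot f(-a)>0$, for large $\Lambda$ we have $a\cdot(f+\Lambda P_a)\ge c>0$ on the closure of the rest of the ball. By the maximum principle for $a\cdot u$, all solutions take their values in the cap after a fixed time. For large $\Lambda$, the field $f+\Lambda P_a$ is strictly contracting on this invariant cap. It has an equilibrium $u_*$ there, and we conclude as in case (b).
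\end{proof}

\subsection{The Navier--Stokes equations with degenerate fractional noise}
Let $\nu>0$, let $\OO=\HH$ be the space of mean zero functions in $H^4(\mathbb T^2)$, and put $\mathcal Su:=\nabla^\perp\Delta^{-1}u$. The vorticity equation is
\begin{equation}\label{ns}
du_t=[\nu\Delta u_t-\mathcal Su_t\cdot\nabla u_t]dt+g_i\,dB^i_t,
\end{equation}
where the $g_i$ are fixed smooth functions of mean zero.

\begin{theorem}
Assume that the span of the $g_i$ contains $\cos x_1$, $\sin x_1$, $\cos(x_1+x_2)$ and $\sin(x_1+x_2)$. Then, for every $\nu>0$ and all $H_i\in(\frac13,\frac12]$, equation \eqref{ns} has a unique stationary solution, and \eqref{rate} holds with $V(\xi)=C\|\xi\|_{L^4}^{4/3}+\log(1+|\xi|)$.
\end{theorem}
\begin{proof}
\emph{A priori bounds.} Let $N:=N_\varepsilon(\X)$, and let $\bar X$ be the piecewise linear interpolation of $X$ along a corresponding partition. Then $|X-\bar X|\le2\varepsilon$ and $\int_0^1|\dot{\bar X}|dt\le\varepsilon N$. Put $z:=g_i(X^i-\bar X^i)$ and $w:=u-z$, so that
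\begin{equation*}
\partial_tw=\nu\Delta w-\mathcal Su\cdot\nabla w-\mathcal Su\cdot\nabla z+\nu\Delta z+g_i\dot{\bar X}^i .
\end{equation*}
Test this equation with $w^3$. The transport term vanishes, and $\int w^2|\nabla w|^2\ge c\int w^4$ because $w$ has mean zero. Thus
\begin{equation*}
\frac d{dt}\|w\|_{L^4}\le-(c-C\varepsilon)\|w\|_{L^4}+C(1+|\dot{\bar X}|).
\end{equation*}
Fixing a small $\varepsilon$, we get $\|u_t\|_{L^4}\le e^{-ct}\|\xi\|_{L^4}+CN$ on $[0,1]$.

The difference $v:=\mathcal S(u-\bar u)$ of two velocity fields satisfies
\begin{equation*}
\frac12\frac d{dt}\|v\|_{L^2}^2+\nu\|\nabla v\|_{L^2}^2\le C\|u\|_{L^4}\|v\|_{L^{8/3}}^2\le C\|u\|_{L^4}\|v\|_{L^2}^{3/2}\|\nabla v\|_{L^2}^{1/2}.
\end{equation*}
By Young's and Gronwall's inequalities, $\|v_t\|_{L^2}\le\exp(C\|\xi\|_{L^4}^{4/3}+CN^{4/3})\|v_0\|_{L^2}$.

Put $P:=2+\|\xi\|_{L^4}+\|\bar\xi\|_{L^4}+N$. Both velocity fields and the increments of $X$ are bounded by $CP$. Hence the solutions are global. The usual bootstrap with the heat semigroup, on intervals of length $cP^{-C}$, gives
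\begin{equation*}
|u_t|\le P^C,\qquad|u_t-\bar u_t|\le P^C\sup_{s\le t}\|v_s\|_{L^2},\qquad t\in[\tfrac12,1].
\end{equation*}
These estimates yield \eqref{lyap} and \eqref{lip} with the stated $V$ and $K=C'N^{4/3}$. Condition \eqref{expmom} follows from Proposition \ref{fbm}(iii).

\emph{H\"ormander's condition.} For constant fields $a,b$ we have $[a,[b,g_0]]=-\mathcal Sa\cdot\nabla b-\mathcal Sb\cdot\nabla a$. For complex exponentials of wave vectors $j$ and $l$, this is the exponential of wave vector $j+l$ multiplied by $\pm(j^\perp\cdot l)(|j|^{-2}-|l|^{-2})$. Starting from the four given modes, this operation generates every nonzero Fourier mode \cite[Section 4.2]{HM06}. Each mode $m$ also lies in the derived algebra, as we see by taking $j=m+m^\perp$ and $l=-m^\perp$.

\emph{Accessibility.} Under the zero control, solutions converge to $u_*=0$ in $\HH$, uniformly on bounded sets. Theorem \ref{main} now applies.
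\end{proof}

\end{document}
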